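\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}^{d-1}}
\newcommand{\half}{\mathfrak{H}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\indy}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}

\begin{document}

\title[Threshold dynamics with independent mobilities]{Threshold dynamics with independent mobilities converges unconditionally to a multiphase mean curvature flow}
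\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the thresholding scheme of Salvador and Esedo\u{g}lu for multiphase mean curvature flow with independently prescribed surface tensions and mobilities. Its convergence was known under the hypothesis that no energy is lost in the limit. We prove without this hypothesis, in every dimension and for any number of phases, that its limit points are rectifiable varifold solutions with quantized density which satisfy an inequality of Brakke type. That inequality is derived on the time-discrete level by variational arguments. It implies that the limit is unique as long as a calibrated classical flow exists.
\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the time-discrete approximation of the multiphase mean curvature flow
\begin{equation}\label{eq:mcf}
 \kappa_{ij}V_{ij}=\sigma_{ij}H_{ij}\quad\text{on }\Sigma_{ij}(t),\qquad 1\le i<j\le N,
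\end{equation}
with balance of forces at the junctions. Here $\Sigma_{ij}$ separates the $i$th from the $j$th phase of a partition of $\R^d$, $d\ge2$. It has normal velocity $V_{ij}$, mean curvature $H_{ij}$, surface tension $\sigma_{ij}$ and mobility $1/\kappa_{ij}$.

Threshold dynamics approximates \eqref{eq:mcf} by alternating a convolution with a pointwise selection of the phase. It was introduced by Merriman, Bence and Osher \cite{MBO}. Esedo\u{g}lu and Otto \cite{EO} recognized it as a minimizing movement scheme for a nonlocal energy $E_h$, and extended it to general surface tensions with $\kappa=\sigma$. Models of grain growth call for mobilities that are independent of the tensions. Salvador and Esedo\u{g}lu \cite{SE} achieved this by superposing two Gaussian kernels.

For two phases, convergence follows from the comparison principle \cite{Ev,BG}. For more phases, convergence to weak solutions was proved by Laux and Otto \cite{LO16,LO20} if $\kappa=\sigma$, and by Laux and Lelmi \cite{LL} for independent mobilities. These theorems are conditional. As in \cite{LS}, it is assumed that
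\begin{equation}\label{eq:hyp}
 \int_0^{t_*}E_h(\chi^h(t))\dd t\longrightarrow\int_0^{t_*}\sum_{i<j}\sigma_{ij}\HH(\Sigma_{ij}(t))\dd t ,
\end{equation}
which has been verified for two phases and mean convex data \cite{FL}. Without \eqref{eq:hyp}, part of the energy might sit in microstructure on the scale of the kernel, and the forces exerted by such a structure need not be those of a surface. We show that this does not happen. In informal terms, the result is the following; see Section \ref{subsec:results} for the full statements.

\begin{thm}
For every initial partition of finite perimeter, threshold dynamics converges along a subsequence, globally in time, to a varifold solution of \eqref{eq:mcf}. At almost every time, the limiting energy measure is rectifiable, and its density is a finite sum of surface tensions. If $\kappa=\sigma$, the limit is a Brakke flow whose mean curvature transports the phases.
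\end{thm}

In outline, our approach parallels the work of Di Francesco and Matthes \cite{DFM} on a convection-diffusion equation, which is the gradient flow of a functional without suitable convexity. Using variations along auxiliary flows \cite{MMS}, they estimate the change of a \emph{localized} functional in one step of the minimizing movement scheme. The limit of this estimate is Kru\v{z}kov's entropy inequality, including a dissipation term, and uniqueness follows a posteriori. Here the localized functional is the energy weighted by a test function, and the entropy inequality is that of Brakke \cite{Bra}. The relative energy method of \cite{FHLS} replaces the doubling of variables. Contractive auxiliary flows are not available, so we use explicit deformations. The expansion of the localized energy in terms of commutators is due to Laux and Otto \cite{LO20}.

The decisive deformation stretches the thin layer that carries the energy, while moving no point very far. It shows that the stress tensor of $E_h$ is degenerate on most of the layer. On the other hand, a coupling of Gaussian vectors expresses each diagonal entry of the stress as an average defect in the triangle inequality (Lemma \ref{lem:stress}). Where that defect is small, the partition is close to a single flat interface. The triangle inequality was used in \cite{EO} to compare the energies at different scales. Testing a positive tensor with a Brenier map is an idea of Serre \cite{Ser}, and the degeneracy of concentrated stresses is a theme of De Philippis and Rindler \cite{DPR}.

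Unconditional results are known for other approximations. We mention the construction of multiphase Brakke flows with equal tensions \cite{KT,ST}, the recent convergence theorem of Laux and Takasao \cite{LT} for a vector-valued Allen--Cahn system, and the work of De Gennaro and Stuvard \cite{DGS} on flat flows. These do not concern thresholding.

We do not prove \eqref{eq:hyp}. Several sheets may collapse onto each other in the limit, and there \eqref{eq:mcf} is obtained only after summation over the sheets.

Section \ref{sec:statement} describes the scheme and the results. The stress tensor is analyzed in Section \ref{sec:stress}. Solutions are constructed in Section \ref{sec:construction}, and Section \ref{sec:unique} treats uniqueness. The stretching vector field is built in the Appendix.

\section*{Notation}
\subsection*{Partitions}
Let $\pp_1,\dots,\pp_N$ be the canonical basis of $\R^N$. A \emph{partition} is a measurable map $\chi:\R^d\to\{\pp_1,\dots,\pp_N\}$. It is \emph{finite} if $\chi-\pp_N\in L^1$. If the phases have finite perimeter, then $\Sigma_{ij}$ is the intersection of the $i$th and the $j$th reduced boundary, and
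\[
 \mu[\chi]=\sum_{i<j}\sigma_{ij}\HH|_{\Sigma_{ij}}.
\]
Pieces of interface are labelled by $\X=\{(i,j,\nu):i\ne j,\ \nu\in\mathbb S^{d-1}\}$, where $\nu$ points from phase $i$ to phase $j$. We regard $\sigma=\sigma_{ij}$, $\kappa=\kappa_{ij}$, $\nu$ and $\iota=\pp_i-\pp_j$ as functions on $\X$. A function is \emph{odd} if it changes sign under the flip $(i,j,\nu)\mapsto(j,i,-\nu)$. For a measure $\omega$ on $\R^d\times\X$, we write $[g\omega]$ for the spatial marginal of $g\omega$.

\subsection*{Mollifications}
The time step is $h$, and $\eps=\sqrt{2h}$, $c_0=\sqrt{\pi/2}$. The letter $Z$ denotes a standard Gaussian vector in $\R^d$. Put $\langle x\rangle=(1+|x|^2)^{1/2}$, let $k$ be the probability density proportional to $\langle x\rangle^{-2d-2}$, and let $k_\ell=\ell^{-d}k(\cdot/\ell)$. Given $\delta\in(0,1]$, we set $\ell=\eps/\delta$ and $\bar g=k_\ell*g$. Then
\begin{equation}\label{eq:shift}
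 |k_\ell(x+\eps a)-k_\ell(x)|\le C\delta\langle a\rangle^{2d+3}k_\ell(x).
\end{equation}

\section{Statement of the problem and results}\label{sec:statement}
\subsection{The thresholding scheme}
We call a symmetric $N\times N$ matrix $a$ \emph{admissible} if $a_{ii}=0$, if $a_{ij}>0$ and $a_{ij}<a_{ik}+a_{kj}$ for distinct indices, and if $a$ is negative definite on $(1,\dots,1)^\perp$. These are the usual conditions, see \cite{EO,LO20}.

Fix finitely many widths $\beta_\alpha>0$ and admissible matrices $\sigma^\alpha$, $\alpha=1,2,\dots$, and define
\[
 P_\alpha g(x)=\EE\,g(x+\eps\beta_\alpha Z),\qquad \K=\sum_\alpha\sigma^\alpha P_\alpha,\qquad
 \sigma=\sum_\alpha\beta_\alpha\sigma^\alpha,\qquad\kappa=\sum_\alpha\beta_\alpha^{-1}\sigma^\alpha .
\]
Starting from $\chi^0$, the scheme sets
\begin{equation}\label{eq:scheme}
 \chi^{n+1}(x)=\pp_i,\quad\text{where $i$ minimizes }(\K\chi^n)_i(x).
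\end{equation}
Ties are broken in any measurable way. We put $\chi^h(t)=\chi^n$ for $nh\le t<(n+1)h$. The energy measures are $\mu^h_t=c_0\eps^{-1}\,\chi^h(t)\cdot\K\chi^h(t)\dd x$.

A single kernel with $\beta_1=1$ gives the scheme of \cite{EO}, and two kernels give that of \cite{SE}. Every pair of admissible matrices $\sigma,\kappa$ is realized by
\[
 \beta_1=\frac1s,\quad\beta_2=s,\qquad\sigma^1=\frac{s(s^2\kappa-\sigma)}{s^4-1},\quad\sigma^2=\frac{s(s^2\sigma-\kappa)}{s^4-1}
\]
with $s$ large, because the admissible matrices form an open convex cone among the symmetric matrices with zero diagonal.

\subsection{Varifold solutions for \eqref{eq:mcf}}
The friction of a sheet is not determined by its energy, so the limit must remember the labels of the sheets. Labelled oriented varifolds were used by Hensel and Laux \cite{HL} together with a global dissipation inequality. We require a local one, and rectifiability. Let $\Theta_\sigma$ be the discrete set of all finite sums of the numbers $\sigma_{ij}$, repetitions allowed.

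\begin{defin}\label{def:sol}
A \emph{varifold solution} with initial datum $\chi^0$ consists of partitions $\chi\in C([0,\infty);L^1_\loc)$ with $\chi(0)=\chi^0$, measures $(\mu_t)_{t\ge0}$ with $\mu_0=\mu[\chi^0]$, a measurable family of flip-invariant measures $\omega_t$ on $\R^d\times\X$ of bounded mass, and an odd function $V\in L^2(\omega_t\dd t)$, with the following properties.
\begin{enumerate}
\item[(a)] For a.e.\ $t$, the measure $\mu_t$ equals $[\sigma\omega_t]$ and is $(d-1)$-rectifiable with density in $\Theta_\sigma$. Moreover, $\nu$ is normal to its tangent plane $\omega_t$-almost everywhere.
\item[(b)] $\nabla\chi=-[(\iota\otimes\nu)\omega_t]$ for a.e.\ $t$, and $\partial_t\chi=[\iota V\omega_t]\dd t$ in the sense of distributions.
\item[(c)] For a.e.\ $t$ and all $\xi\in C^1_c(\R^d;\R^d)$,
\[
 \int\sigma(\Id-\nu\otimes\nu):\nabla\xi\dd\omega_t=-\int\kappa V\nu\cdot\xi\dd\omega_t.
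\]
\item[(d)] For all $0\le t_1<t_2$ and all non-negative $\varphi\in C_c^\infty([0,\infty)\times\R^d)$,
\begin{equation}\label{eq:brakke}
 \int\varphi\dd\mu_t\Big|_{t=t_1}^{t=t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\sigma\partial_t\varphi+\sigma V\nu\cdot\nabla\varphi-\kappa V^2\varphi\big)\dd\omega_t\dd t .
\end{equation}
\end{enumerate}
\end{defin}

\subsection{Main results}\label{subsec:results}
\begin{thm}\label{thm:main}
Let $d,N\ge2$, and let $\chi^0$ be a finite partition of finite perimeter. Every sequence $h\downarrow0$ has a subsequence for which there is a varifold solution $(\chi,\mu,\omega,V)$ with initial datum $\chi^0$ such that, for every $t\ge0$, $\chi^h(t)\to\chi(t)$ in $L^1_\loc$ and $\mu^h_t\to\mu_t$ weakly-$*$.
\end{thm}

The geometric content of Definition \ref{def:sol} is as follows.

\begin{prop}\label{prop:geom}
For a varifold solution, define $H,v\in L^2(\mu_t\dd t)$ by $H\mu_t=[\kappa V\nu\,\omega_t]$ and $v\mu_t=[\sigma V\nu\,\omega_t]$.
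\begin{enumerate}
\item[(i)] For a.e.\ $t$, $H$ is the generalized mean curvature of $\mu_t$, and $\mu_t\ge\mu[\chi(t)]$. Moreover, $\partial_t\chi+v\cdot\nabla\chi=0$.
\item[(ii)] For a.e.\ $t$, $\kappa_{ij}v=\sigma_{ij}H$ holds a.e.\ on the part of $\Sigma_{ij}(t)$ where $\mu_t$ has density $\sigma_{ij}$.
\item[(iii)] If $\kappa=\sigma$, then $v=H$, and $\mu$ is a Brakke flow: for $\varphi,t_1,t_2$ as in {\rm(d)},
\[
 \int\varphi\dd\mu_t\Big|_{t=t_1}^{t=t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\varphi+H\cdot\nabla\varphi-|H|^2\varphi\big)\dd\mu_t\dd t.
\]
It is integral if all surface tensions equal one.
\end{enumerate}
\end{prop}

Following \cite{FHLS}, we call a family $(\hat\chi(t))_{0\le t\le t_*}$ of partitions of finite perimeter \emph{calibrated} if there are compactly supported vector fields $\xi_1,\dots,\xi_N\in C^1([0,t_*]\times\R^d)$ and $B\in C([0,t_*];C^1(\R^d))$ with the following properties. First, $\partial_t\hat\chi+B\cdot\nabla\hat\chi=0$ with initial value $\hat\chi(0)$. Second, $\xi_{ij}=(\xi_i-\xi_j)/\sigma_{ij}$ is the normal on $\hat\Sigma_{ij}(t)$. Third, with $D_t=\partial_t+B\cdot\nabla$ and $d_{ij}=\min\{1,\dist(\cdot,\hat\Sigma_{ij}(t))\}$,
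\begin{equation}\label{eq:calib}
\begin{aligned}
 |\xi_{ij}|&\le1-cd_{ij}^2, & D_t\xi_{ij}+(\nabla B)^{\mathsf T}\xi_{ij}&=O(d_{ij}),\\
 \xi_{ij}\cdot D_t\xi_{ij}&=O(d_{ij}^2),\qquad & \kappa_{ij}B\cdot\xi_{ij}+\sigma_{ij}\dv\xi_{ij}&=O(d_{ij}).
\end{aligned}
\end{equation}
For $\kappa=\sigma$, such fields are constructed in \cite{FHLS} for regular planar network flows before the first change of topology. We do not address their construction for other $\kappa$.

\begin{thm}\label{thm:unique}
If $\hat\chi$ is calibrated and $\hat\chi(0)=\chi^0$, then every varifold solution with initial datum $\chi^0$ satisfies $\chi=\hat\chi$ on $[0,t_*]$. Hence the whole family $\chi^h$ converges to $\hat\chi$ on that interval.
\end{thm}

\section{The stress tensor of the thresholding energy}\label{sec:stress}
\subsection{Fundamental definitions and the auxiliary flow}
Define the symmetric bilinear form $\B(a,b)=c_0\eps^{-1}\int a\cdot\K b\dd x$ and the energy $E_h(\chi)=\B(\chi,\chi)$. Let $R_\alpha$ be the Gaussian convolution with $R_\alpha^2=P_\alpha$. If the components of a finite measure $a$ sum to zero, then
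\begin{equation}\label{eq:neg}
 -\B(a,a)\ge\frac c\eps\sum_\alpha\|R_\alpha a\|_{L^2}^2 .
\end{equation}

Until the end of Section \ref{subsec:rect} we consider one step of the scheme. Thus $\chi$ is a finite partition with $E_h(\chi)\le E_0$, and $\tilde\chi$ is its successor. Constants may depend on $d$, $N$, $\beta_\alpha$, $\sigma^\alpha$ and $E_0$, and $\eps$ is small. The symbol $o(1)$ denotes a quantity that tends to zero with $\eps$, \emph{uniformly in $\chi$}. Put
\[
 u=\K\chi,\qquad w=\tilde\chi-\chi,\qquad l=-\frac{2c_0}\eps\,w\cdot u\ge0,\qquad\Lambda=1+\frac{E_h(\chi)-E_h(\tilde\chi)}h .
\]
Since $P_\alpha\chi\to\pp_N$ at infinity, $\tilde\chi$ is finite. We have $E_h(\chi)-E_h(\tilde\chi)=\int l\dd x-\B(w,w)$. Hence $\Lambda\ge1$, and
\begin{equation}\label{eq:diss}
 \int l\dd x\le h\Lambda,\qquad\|R_\alpha w\|_{L^2}^2\le C\eps h\Lambda .
\end{equation}
Along the scheme, $\Lambda$ is bounded in $L^1$ on bounded time intervals. Errors of size $o(1)\Lambda$ are therefore negligible.

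The functions $\rho^\alpha(x,y)=\chi(x)\cdot\sigma^\alpha\chi(y)$ are symmetric and obey the triangle inequality. Set $F(x,z)=c_0\eps^{-1}\sum_\alpha\rho^\alpha(x,x+\eps\beta_\alpha z)$. The energy density and the \emph{stress tensor} are
\[
 m(x)=\EE F(x,Z)=\frac{c_0}{\eps}\chi\cdot u,\qquad T(x)=\EE\big[(2\,\Id-Z\otimes Z)F(x,Z)\big].
\]
The function $z\mapsto\int F(x,z)\dd x$ is subadditive, with Gaussian mean $E_h(\chi)$. Averaging over the splittings $z=a+(z-a)$, $|a|\le1$, bounds it on the unit ball. Hence
\begin{equation}\label{eq:Fbound}
 \int F(x,z)\dd x\le C\langle z\rangle .
\end{equation}
For $\xi\in C^2_b(\R^d;\R^d)$, symmetrization with respect to the two arguments of $\rho^\alpha$ and Taylor's formula give
\begin{equation}\label{eq:sym}
 \frac{2c_0}\eps\sum_\alpha\int\EE\Big[\Big(\dv\xi+\frac{Z\cdot\xi}{\eps\beta_\alpha}\Big)\rho^\alpha(x,x+\eps\beta_\alpha Z)\Big]\dd x=\int T:\nabla\xi\dd x+O(\eps\|\nabla^2\xi\|_\infty).
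\end{equation}
For compactly supported $\xi$, the left-hand side equals $-2\B(\chi,\xi\cdot\nabla\chi)$, the inner variation of $E_h$.

\begin{lem}\label{lem:fv}
For all $\xi\in C^2_b$, we have $\big|\int T:\nabla\xi\dd x\big|\le C\Lambda\big(\|\xi\|_\infty+\eps\|\nabla^2\xi\|_\infty\big)$.
\end{lem}
\begin{proof}
Normalize the last bracket to one. Then $\|\nabla\xi\|_\infty\le C\eps^{-1/2}$, and $\Phi=\mathrm{id}+h\xi$ is a diffeomorphism. By \eqref{eq:scheme}, $\tilde\chi\cdot u\le(\chi\circ\Phi^{-1})\cdot u$ pointwise, so
\[
 -h\Lambda\le2\B(\chi\circ\Phi^{-1}-\chi,\chi)
 =\frac{2c_0}\eps\sum_\alpha\int\EE\Big[\Big(\det\nabla\Phi\;e^{\frac{\eps Z\cdot\xi}{2\beta_\alpha}-\frac{\eps^2|\xi|^2}{8\beta_\alpha^2}}-1\Big)\rho^\alpha(x,x+\eps\beta_\alpha Z)\Big]\dd x.
\]
The round bracket equals $h(\dv\xi+Z\cdot\xi/(\eps\beta_\alpha))+O(he^{C|Z|})$. By \eqref{eq:Fbound} and \eqref{eq:sym}, the right-hand side is $h\int T:\nabla\xi+O(h)$. Now replace $\xi$ by $-\xi$.
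\end{proof}

\subsection{Positivity of the stress}
Fix a unit vector $e$, and let $\gamma$ be the standard Gaussian density on $\R$. Let $(a,b)\in(0,\infty)^2$ have the probability density $2(a+b)\gamma(a+b)$. Then $a$ and $b$ each have the density $2\gamma(s)$, and $a+b$ has the density $2s^2\gamma(s)$. Independently, let $U',W'$ be jointly Gaussian standard vectors in $e^\perp$ with cross-covariance $-\frac12\Id$. Then $U'+W'$ is again standard, and it is independent of $U'-W'$. Put
\[
 U=ae+U',\qquad W=be+W' .
\]
For every even function $f$ of polynomial growth, it follows that
\begin{equation}\label{eq:coupling1}
 \EE\big[f(U)+f(W)-f(U+W)\big]=\EE\big[(2-(Z\cdot e)^2)f(Z)\big].
\end{equation}
For a unit vector $e'\perp e$, let $p=\frac13((U-W)\cdot e')^2-1$. Then $\EE[p\,|\,U+W]=0$ and $\EE[p\,|\,U]=\frac34((U\cdot e')^2-1)$, and likewise for $W$. Therefore
\begin{equation}\label{eq:coupling2}
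 \EE\big[p\,\big(f(U)+f(W)-f(U+W)\big)\big]=\tfrac32\,\EE\big[((Z\cdot e')^2-1)f(Z)\big].
\end{equation}
Given $\delta\in(0,1]$, define the averaged defect in the triangle inequality by
\[
 \Delta_x(z,z')=\frac{c_0}\eps\sum_\alpha\int k_\ell(x-y)\big[\rho^\alpha(y,y')+\rho^\alpha(y',y'')-\rho^\alpha(y,y'')\big]\dd y\ge0,
\]
where $y'=y+\eps\beta_\alpha z$ and $y''=y'+\eps\beta_\alpha z'$. Put $D_e(x)=\EE\Delta_x(U,W)$ and $D=\min_eD_e$.

\begin{lem}\label{lem:stress}
At every point and for every unit vector $e$, we have $0\le D_e\le C\bar m$ and
\begin{equation}\label{eq:stress}
 |e\cdot\bar Te-D_e|\le C\delta\bar m,\qquad
 \big|\bar T-\bar m(\Id-e\otimes e)\big|^2\le C\bar m\,(D_e+\delta\bar m).
\end{equation}
\end{lem}
\begin{proof}
Fix $x$ and let $f(z)=(k_\ell*F(\cdot,z))(x)$. By \eqref{eq:shift}, with $n=2d+3$,
\begin{gather*}
 |f(-z)-f(z)|\le C\delta\langle z\rangle^nf(z),\\
 \big|f(z)+f(z')-f(z+z')-\Delta_x(z,z')\big|\le C\delta\langle z\rangle^nf(z').
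\end{gather*}
In particular, $f(z+z')\le f(z)+C\langle z\rangle^nf(z')$. Averaging as for \eqref{eq:Fbound} gives $f\le C\bar m$ on the unit ball, and then
\begin{equation}\label{eq:fbound}
 f(z)\le C\langle z\rangle^{n+1}\bar m .
\end{equation}
So $\Delta_x/\bar m$ has polynomial growth, and \eqref{eq:coupling1}, \eqref{eq:coupling2} yield
\[
 D_e=e\cdot\bar Te+O(\delta\bar m),\qquad\EE[p\,\Delta_x(U,W)]=\tfrac32(\bar m-e'\cdot\bar Te')+O(\delta\bar m).
\]
Since $\Delta_x\ge0$, the Cauchy--Schwarz inequality gives $|\EE[p\Delta_x]|^2\le D_e\,\EE[p^2\Delta_x]\le CD_e\bar m$. This controls the block of $\bar T$ on $e^\perp$. By the first identity, applied in all directions, $\bar T+C\delta\bar m\,\Id$ is positive semi-definite. Hence $|e\cdot\bar Te'|^2\le C\bar m(D_e+\delta\bar m)$.
\end{proof}

\subsection{Flatness on the scale of the kernel}
Write $\chi_x(z)=\chi(x+\eps z)$. We measure distances between partitions in the norm $\int|\cdot|\,e^{-|z|}\dd z$, which metrizes their $L^1_\loc$-convergence. Let $\half$ be the compact set consisting of the constant partitions and of those with two phases separated by a hyperplane. Put $q(x)=\min_j\dist(\chi_x,\pp_j)$. Both $q(x)$ and $\dist(\chi_x,\half)$ are continuous, and they change by a factor less than $3$ when $x$ moves by at most $\eps$.

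Fix $q_0>0$ so small that $q(x)<q_0$ has two consequences: the nearest phase $j(x)$ is unique, and $u_i(x)\ge u_{j(x)}(x)+c$ for $i\ne j(x)$. Define the compact sets
\[
 S=\{q\ge q_0\},\qquad S_R=\{\dist(\cdot,S)\le R\eps\}.
\]

\begin{lem}\label{lem:layer}
For $R\ge1$,
\[
 |S_R|\le CR^d\eps,\qquad\int_{\R^d\setminus S_R}m\le C(h\Lambda+R^{-1}),\qquad\eps\,k_\eps*m\ge cR^{-2d-2}\ \text{ on }S_R.
\]
Moreover, the integral of $\bar m$ outside $A_\delta:=S_{2/\delta^2}$ is at most $C(h\Lambda+\delta)$.
\end{lem}
\begin{proof}
We have $q(x)\le\int|\chi(x+\eps z)-\chi(x)|e^{-|z|}\dd z$. Thus $\int q\le C\eps$ by \eqref{eq:Fbound}, and $k_\eps*q\le C\eps\,k_\eps*m$ by \eqref{eq:fbound} with $\delta=1$. Since $q\ge q_0/3$ on $S_1$, an $\eps$-separated subset of $S$ has at most $C\eps^{1-d}$ points. The first and the third estimate follow.

On $Y=\{x\notin S:\chi(x)\ne\pp_{j(x)}\}$ we have $l\ge c/\eps$, so $|Y|\le C\eps h\Lambda$. If $x\notin S_R$, then $j(\cdot)$ is constant on $B_{R\eps}(x)$. For $y$ in that ball, $\chi(x)\ne\chi(y)$ forces $x\in Y$ or $y\in Y$. Such pairs contribute at most $C|Y|/\eps$ to the integral of $m$. More distant pairs contribute at most $C/R$, by \eqref{eq:Fbound}. For the last claim, take $R=\delta^{-2}$ and note that $k_\ell$ has mass at most $C\delta$ outside $B_{R\eps}$.
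\end{proof}

\begin{prop}\label{prop:defect}
If $\eps^{1/(3d)}\le\delta\le1$, then $\int D\dd x\le C\delta\Lambda$.
\end{prop}
\begin{proof}
The integral outside $A_\delta$ is estimated by Lemma \ref{lem:layer}, because $D\le C\bar m$. Next, $|A_\delta|^{1/d}\le C\delta^{-2}\eps^{1/d}\le C\delta$. Lemma \ref{lem:field} provides a Lipschitz field $\xi$ with $|\xi|\le C\delta$ and symmetric gradient $0\le\nabla\xi\le\Id$, such that $\dv\xi\ge\frac12$ on $A_\delta$. Diagonalizing $\nabla\xi$ and using \eqref{eq:stress}, we find
\[
 \bar T:\nabla\xi\ge\tfrac12D\,\indy_{A_\delta}-C\delta\bar m .
\]
On the other hand, $\int\bar T:\nabla\xi=\int T:\nabla\bar\xi\le C\delta\Lambda$ by Lemma \ref{lem:fv}, since $\eps|\nabla^2\bar\xi|\le C\eps/\ell=C\delta$.
\end{proof}

\begin{cor}\label{cor:flat}
For every $\eta>0$, $\ |\{x:\dist(\chi_x,\half)>\eta\}|\le C_\eta\,\eps^{1+1/(3d)}\Lambda$.
\end{cor}
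\begin{proof}
For a map $X$ from $\R^d$ to the convex hull of the $\pp_i$, define
\[
 \mathcal P_e(X)=\sum_{i,j}\sum_{k\notin\{i,j\}}\int\EE\big[X_i(y)\,X_k(y+\beta_1U)\,X_j(y+\beta_1(U+W))\big]\exp(-|y|)\dd y .
\]
This is a trilinear expression whose kernel lies in $L^1(\R^{3d})$ and depends continuously on $e$. So $\mathcal P_e(X)$ is jointly continuous in $e$ and in $X$, for weak-$*$ convergence. The kernel is positive on all triples of points whose $e$-coordinates increase.

Suppose $\mathcal P_e(X)=0$, and let $\lambda_i$ be the image of $X_i\exp(-|y|)\dd y$ under $y\mapsto y\cdot e$. These measures have no atoms, and their sum has full support. If $k\notin\{i,j\}$, then $\lambda_i\otimes\lambda_k\otimes\lambda_j$ gives no mass to increasing triples. Considering all orderings of three different indices, we see that at most two of the $\lambda_i$ are non-zero. Taking $i=j$, we see that neither of them charges the convex hull of the support of the other. Hence $X\in\half$.

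Weak-$*$ convergence of partitions to a partition is strong in $L^1_\loc$. By compactness, $\mathcal P_e(X)\ge c_\eta>0$ for all $e$ and all partitions $X$ with $\dist(X,\half)>\eta$. The strict triangle inequality for $\sigma^1$ and \eqref{eq:shift} show that the convolution of $x\mapsto\mathcal P_e(\chi_x)$ with $k_\ell$ is at most $C\eps D_e$. Thus
\[
 c_\eta\,k_\ell*\indy_{\{\dist(\chi_x,\half)>\eta\}}\le C\eps D.
\]
Integrate, and apply Proposition \ref{prop:defect} with $\delta=\eps^{1/(3d)}$.
\end{proof}

\section{Construction of varifold solutions}\label{sec:construction}
\subsection{Discrete interfaces}
Choose $\eta=\eta(\eps)\to0$ so slowly that $C_{\eta/3}\,\eps^{1/(3d)}|\log\eps|^d\to0$. Let
\[
 \NN=\{x:\dist(\chi_x,\half)>\eta\},\qquad\NN_a=\{\dist(\cdot,\NN)<a\eps|\log\eps|\}.
\]
Corollary \ref{cor:flat} and the covering argument from Lemma \ref{lem:layer} give
\begin{equation}\label{eq:N}
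 |\NN_4|=o(1)\,\eps\Lambda .
\end{equation}
Across the distance $\eps|\log\eps|$, all our Gaussian kernels have tails of size $O(\eps^{10})$.

Call $x$ \emph{flat} if $\dist(\chi_x,\half)\le3\eta$. All points within distance $\eps$ of $\R^d\setminus\NN$ are flat. Uniform statements about flat points are proved by the following \emph{blow-up argument}. Along any sequence of flat points with $\eps\to0$, a subsequence of $\chi_x$ converges to some $X\in\half$, and $u(x+\eps\,\cdot)$ converges in $C^\infty_\loc$. If $X$ is constant, the limit of $u$ has a strict minimal component. Otherwise, let $i,j$ be its phases, and let $\tau$ be the signed distance to the hyperplane, positive in phase $i$. With $t_\alpha=\mathbb P(\beta_\alpha Z_1>\tau)$, the limit satisfies
\begin{align*}
 u_j-u_i&=\sum_\alpha(1-2t_\alpha)\sigma^\alpha_{ij},\\
 u_k-u_i&=\sum_\alpha\big[t_\alpha(\sigma^\alpha_{ik}+\sigma^\alpha_{kj}-\sigma^\alpha_{ij})+(1-2t_\alpha)\sigma^\alpha_{ik}\big]\ge c\qquad(\tau\ge0,\ k\ne i,j).
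\end{align*}
The first expression is increasing in $\tau$, with slope $\kappa_{ij}/c_0$ at its zero $\tau=0$. Consequently, $\tilde\chi_x\to X$ as well. Also, the rescaled set of points where the minimum in \eqref{eq:scheme} is attained more than once converges smoothly to the hyperplane.

Define
\[
 G_{ij}=\frac{c_0\eps}{\kappa_{ij}}(u_j-u_i),\qquad\nu_{ij}=-\frac{\nabla G_{ij}}{|\nabla G_{ij}|},\qquad\Gamma_{ij}=\{x\text{ flat}:u_i=u_j=\min_ku_k\},
\]
and let $\Gamma$ be the union of the $\Gamma_{ij}$. Let $\omega$ be the flip-invariant measure with
\[
 \int g\dd\omega=\frac12\sum_{i\ne j}\int_{\Gamma_{ij}}g(x,i,j,\nu_{ij}(x))\dd\HH .
\]
By blow-up, $\HH(\Gamma\cap B_\eps(y))\le C\eps^{d-1}$ for all $y$. Since $\Gamma\subset S$, Lemma \ref{lem:layer} and \eqref{eq:N} imply
\begin{equation}\label{eq:area}
 \HH(\Gamma)\le C,\qquad\HH(\Gamma\cap\NN_3)=o(1)\Lambda .
\end{equation}

\begin{lem}\label{lem:compare}
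Let $(f,g)$ be one of the pairs $(m,\sigma)$, $(T,\sigma(\Id-\nu\otimes\nu))$, $(\nabla P_1\chi,-\iota\otimes\nu)$. For each fixed $\delta$,
\[
 \|k_\ell*(f-[g\omega])\|_{L^1}\le C\delta+o(1)\Lambda .
\]
In particular, $\int\varphi f\dd x=\int\varphi g\dd\omega+o(1)\Lambda$ for $\varphi$ in a bounded subset of $W^{1,\infty}$.
\end{lem}
\begin{proof}
Consider first a planar interface. Then $f$ depends only on the normal coordinate and has Gaussian decay on the scale $\eps$. Its integral along a normal line is $g$. For the first two pairs, this holds because $F(\cdot,z)$ has the line integral $c_0\sigma_{ij}|z\cdot\nu|$, and $c_0\EE|Z_1|=1$, $c_0\EE|Z_1|^3=2$. By \eqref{eq:shift}, $|k_\ell*(f-[g\omega])|\le C\delta\bar m$ in this case.

In general, blow-up gives $|k_\ell*(f-[g\omega])|\le C\delta\bar m+o(1)/\eps$ outside $\NN_1$. We integrate this over $A_\delta\setminus\NN_1$, which has measure at most $C\delta^{-2d}\eps$. On $\NN_1$, both terms are bounded by $C/\eps$, and \eqref{eq:N} applies. Outside $A_\delta$, we use Lemma \ref{lem:layer} together with $|\bar f|\le C\bar m$, which follows from \eqref{eq:fbound}, and the fact that $\Gamma\subset S$. The last assertion follows since $\delta$ is arbitrary and $\Lambda\ge1$.
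\end{proof}

\subsection{Derivation of the discrete Brakke inequality}
In the step from $\chi$ to $\tilde\chi$, phase $i$ invades phase $j$ on the set $I_{ij}=\{\chi=\pp_j,\ \tilde\chi=\pp_i\}$. There, $w=\iota$, $G_{ij}\ge0$ and $l=\kappa_{ij}G_{ij}/h$. Put
\[
 I'_{ij}=\{x\in I_{ij}\setminus\NN:G_{ij}\le\eps^{3/2}\},\qquad
 \int g\dd J=\frac1h\sum_{i\ne j}\int_{I'_{ij}}g(x,i,j,\nu_{ij}(x))\dd x ,
\]
and let $I$ and $I'$ be the unions of the $I_{ij}$ and of the $I'_{ij}$.

Every blow-up at points of $I'_{ij}$ is an interface between $i$ and $j$ through the origin. So $|\nabla G_{ij}|=1+o(1)$ and $|\nabla^2G_{ij}|\le C/\eps$ within distance $2\eps^{3/2}$ of such a point $x$. The gradient line of $G_{ij}$ through $x$ therefore meets $\Gamma_{ij}$ at a point $y$ within that distance, and
\begin{equation}\label{eq:coord}
 x\mapsto(y,G_{ij}(x))\in\Gamma_{ij}\times[0,\infty)\quad\text{is injective on $I'_{ij}$, with Jacobian }1+o(1).
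\end{equation}

\begin{lem}\label{lem:invade}
For $1\le\lambda\le\eps^{-1/2}$, the mass of $J$ is at most $C(\lambda+\Lambda/\lambda)$. Moreover,
\begin{equation}\label{eq:I}
 |I\setminus(I'\cup\NN)|+|I'\cap\NN_2|=o(1)\,h\Lambda,\qquad|I|=o(1)\,\eps\Lambda,
\end{equation}
and for all $Y:\R^d\to\R^N$ with $|Y|\le1$,
\begin{equation}\label{eq:remove}
 \int_{I\setminus I'}w\cdot R_\alpha Y\dd x=o(1)\,h\Lambda .
\end{equation}
\end{lem}
\begin{proof}
By \eqref{eq:diss}, $|I_{ij}\cap\{G_{ij}>\lambda h\}|\le Ch\Lambda/\lambda$ for every $\lambda>0$. This settles the first term in \eqref{eq:I}. Together with \eqref{eq:coord}, it gives for each Borel set $A$
\[
 h^{-1}|I'\cap A|\le C\lambda\,\HH(\Gamma\cap(A+B_\eps))+C\Lambda/\lambda .
\]
Choose $A=\R^d$, and then $A=\NN_2$ with $\lambda$ large. By \eqref{eq:area} and \eqref{eq:N}, the mass bound and \eqref{eq:I} follow.

Split $Y=Y'+Y''$ with $Y'=Y\indy_{\NN_1}$. Since $R_\alpha Y''=O(\eps^{10})$ on $\NN$, \eqref{eq:I} implies \eqref{eq:remove} for $Y''$. Since $R_\alpha Y'=O(\eps^{10})$ outside $\NN_2$, it also shows that $\int_{I'}w\cdot R_\alpha Y'=o(1)h\Lambda$. Finally, by \eqref{eq:diss} and \eqref{eq:N},
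\[
 \Big|\int_I w\cdot R_\alpha Y'\Big|\le\|R_\alpha w\|_{L^2}|\NN_1|^{1/2}=o(1)h\Lambda.\qedhere
\]
\end{proof}

Denote by $\tilde m$ and $\tilde T$ the energy density and the stress of $\tilde\chi$.

\begin{prop}\label{prop:step}
Let $0\le\varphi\in C^\infty_c(\R^d)$, $\xi\in C^\infty_c(\R^d;\R^d)$, and let $b\in C_c(\R^d\times\X)$ be odd. Up to errors $o(1)\Lambda$, uniformly for $\varphi,\xi,b$ in compact families,
\begin{align}
 \frac1h\int\varphi w\dd x&=\int\varphi\iota\dd J,\label{eq:s1}\\
 \int\tilde T:\nabla\xi\dd x&=-\int\kappa\,\nu\cdot\xi\dd J,\label{eq:s2}\\
 \frac1h\int\varphi\,l\dd x&\ge\int\varphi\kappa b\dd J-\frac12\int\varphi\kappa b^2\dd\omega,\label{eq:s3}\\
 \frac1h\int\varphi(\tilde m-m)\dd x&\le\int\big(\sigma\nu\cdot\nabla\varphi-2\varphi\kappa b\big)\dd J+\int\varphi\kappa b^2\dd\omega.\label{eq:s4}
\end{align}
\end{prop}
\begin{proof}
\emph{Transport.} Identity \eqref{eq:s1} follows from \eqref{eq:remove}, because $\varphi=R_1\varphi+O(\eps^2)$.

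\emph{Balance of forces.} Let $X$ be $\chi$ or $\tilde\chi$. The function $\eps P_\alpha(\xi\cdot\nabla X)$ is the image under $R_\alpha$ of the bounded function $\eps R_\alpha(\xi\cdot\nabla X)$. By blow-up, it equals $-(\nu\cdot\xi)\iota/(\sqrt{2\pi}\beta_\alpha)+o(1)$ on $I'$. Since $\iota\cdot\sigma^\alpha\iota=-2\sigma^\alpha_{ij}$, we obtain from \eqref{eq:remove} that
\begin{equation}\label{eq:alpha}
 \frac{c_0}h\int w\cdot\sigma^\alpha\,\eps P_\alpha(\xi\cdot\nabla X)\dd x=\int\frac{\sigma^\alpha_{ij}}{\beta_\alpha}\,\nu\cdot\xi\dd J+o(1)\Lambda .
\end{equation}
The partition $\tilde\chi$ minimizes $\B(\cdot,\chi)$. Varying it along the flow of $\xi$ gives $\B(\chi,\xi\cdot\nabla\tilde\chi)=0$. By \eqref{eq:sym}, $\int\tilde T:\nabla\xi=-2\B(w,\xi\cdot\nabla\tilde\chi)+O(\eps)$. Summation of \eqref{eq:alpha} over $\alpha$ yields \eqref{eq:s2}.

\emph{First half of the dissipation.} On $I'_{ij}$ we have $l\ge\kappa b-\kappa(b-G_{ij}/h)_+$. By \eqref{eq:coord},
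\[
 \frac1h\int_{I'_{ij}}\varphi\,(b-G_{ij}/h)_+\dd x\le\frac12\int_{\Gamma_{ij}}\varphi\,b(x,i,j,\nu_{ij})_+^2\dd\HH+o(1).
\]
Since $b$ is odd, summation over $i\ne j$ gives \eqref{eq:s3}.

\emph{Second half of the dissipation.} The function $\zeta=\sqrt\varphi$ is Lipschitz. By symmetry of the kernel, $\B(\varphi w,w)=\B(\zeta w,\zeta w)+O(\eps|I|)$, and $\eps|I|=o(1)h\Lambda$. We compare $\zeta w$ with the measure
\[
 a=h\zeta\,\indy_{\R^d\setminus\NN_1}[b\iota\,\omega],
\]
which describes a displacement of the sheets with velocity $b$. We have $|\K a|\le C\eps$ everywhere, and $\K a=O(\eps^{10})$ on $\NN$. On $(I'\cup\Gamma)\setminus\NN_2$, blow-up gives
\[
 \frac{2c_0}\eps\,\iota\cdot\K a=\frac{2c_0}{\eps}\,h\zeta b\sum_\alpha\frac{-2\sigma^\alpha_{ij}}{\sqrt{2\pi}\beta_\alpha\eps}+o(1)=-\zeta\kappa b+o(1).
\]
Apply \eqref{eq:neg} to $\zeta w-a$, and use \eqref{eq:area} and \eqref{eq:I}:
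\begin{equation}\label{eq:quad}
 \B(\zeta w,\zeta w)\le2\B(\zeta w,a)-\B(a,a)=-h\int\varphi\kappa b\dd J+\frac h2\int\varphi\kappa b^2\dd\omega+o(1)h\Lambda .
\end{equation}

\emph{Energy flux.} By bilinearity,
\[
 \int\varphi(\tilde m-m)\dd x=-\int\varphi\,l\dd x+\B(\varphi w,w)+\frac{c_0}\eps\sum_\alpha\int w\cdot\sigma^\alpha\big(P_\alpha(\varphi\chi)-\varphi P_\alpha\chi\big)\dd x .
\]
Taylor's formula and Gaussian integration by parts show that, uniformly in $x$,
\[
 P_\alpha(\varphi\chi)-\varphi P_\alpha\chi=\eps^2\beta_\alpha^2P_\alpha(\nabla\varphi\cdot\nabla\chi)+O(\eps^2).
\]
By \eqref{eq:alpha} and \eqref{eq:I}, the last sum therefore contributes $h\int\sigma\nu\cdot\nabla\varphi\dd J+o(1)h\Lambda$. With \eqref{eq:s3} and \eqref{eq:quad}, this proves \eqref{eq:s4}.
\end{proof}

\subsection{Rectifiability and quantization}\label{subsec:rect}
Let $\VV_\eps$ be the rectifiable varifold carried by $\Gamma$, with multiplicity $\sigma_{ij}$ on $\Gamma_{ij}$. Its first variation is $\delta\VV_\eps(\xi)=\int\sigma(\Id-\nu\otimes\nu):\nabla\xi\dd\omega$.

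\begin{prop}\label{prop:rect}
Consider a sequence of partitions with $\eps\to0$, $\Lambda$ bounded, and $m\dd x\to\mu$ weakly-$*$. Then $\mu$ is $(d-1)$-rectifiable with density in $\Theta_\sigma$, and $\VV_\eps$ converges to the associated varifold.
\end{prop}
\begin{proof}
Constants may now depend on the bound for $\Lambda$. We may assume $m\not\equiv0$.

\emph{Step 1: monotonicity.} As for phase fields \cite{Ilm,RS}, we need to control the deviation of the stress from that of a surface on all scales. Put $\theta(x,r)=r\,k_r*m(x)$. For a bounded Borel set $A$ and $\eps\le r\le1$, define
\[
 g=\frac{\indy_A\,m}{k_r*m},\qquad\phi=k_r*g,\qquad\xi(y)=\int(y-x)k_r(y-x)g(x)\dd x .
\]
The integral of $g$ over any cube of side $r$ is at most $Cr^d$. Hence $|\phi|+r|\nabla\phi|\le C$, and $|\nabla^n\xi|\le Cr^{1-n}$ for $n\le2$. Since $k$ is radially decreasing, $\nabla\xi=\phi\,\Id-M$ with $M$ positive semi-definite. Differentiation gives
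\[
 r\partial_r\int_A\log\theta(x,r)\,m(x)\dd x=\int\big(\tr M-(d-1)\phi\big)m\dd y .
\]
Choose $\delta=\max\{(\eps/r)^{1/2},\eps^{1/(3d)}\}$. Replacing $m$ by $\bar m$ on the right costs at most $C\ell/r\le C\delta$. For every unit vector $e$, we have $\tr M-(d-1)\phi\ge-(\Id-e\otimes e):\nabla\xi$. With the minimizing $e$ in \eqref{eq:stress}, this gives pointwise
\[
 \big(\tr M-(d-1)\phi\big)\bar m\ge-\bar T:\nabla\xi-C\bar m^{1/2}(D+\delta\bar m)^{1/2}.
\]
By Lemma \ref{lem:fv} and Proposition \ref{prop:defect}, the integral of the right-hand side is at least $-C(r+\delta^{1/2})$. Since $\int_\eps^1(r+\delta^{1/2})\dd r/r\le C$, we conclude that
\[
 \int_A\log\frac{\theta(x,r)}{\theta(x,\eps)}\,m(x)\dd x\ge-C\qquad\text{for all $A$ and all }\eps\le r\le1.
\]

\emph{Step 2: rectifiability.} By Step 1, the set $\{\theta(\cdot,r)<\exp(-R)\theta(\cdot,\eps)\}$ has $m$-measure at most $C/R$. By Lemma \ref{lem:layer}, there is $c_R>0$ such that $\{\theta(\cdot,r)<c_R\}$ has $m$-measure at most $C/R+Ch$. For fixed $r$, $\theta(\cdot,r)\to r\,k_r*\mu$ locally uniformly. Hence
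\[
 \mu\{r\,k_r*\mu<c_R\}\le C/R\qquad(0<r\le1,\ R\ge1).
\]
If $r^{1-d}\mu(B_r(x))\to0$, then $r\,k_r*\mu(x)\to0$. By Fatou's lemma, $\mu$ has positive upper $(d-1)$-density $\mu$-almost everywhere.

By Lemmas \ref{lem:compare} and \ref{lem:fv}, any limit varifold of $\VV_\eps$ has weight $\mu$ and bounded first variation. Allard's theorem \cite[5.5]{All72} states that a varifold with locally bounded first variation and almost everywhere positive upper density is rectifiable. So the limit is determined by $\mu$, and the whole sequence converges.

\emph{Step 3: first variation of $\VV_\eps$.} Let $0\le\psi\le1$ vanish on $\NN_1$ and equal one outside $\NN_2$, with $\eps|\nabla\psi|\le1/|\log\eps|$. Near the support of $\psi$, $\Gamma$ is a smooth hypersurface without boundary, with locally constant labels and curvature $o(1)/\eps$. Hence $\delta(\psi\VV_\eps)$ is a measure of mass $o(1)/\eps$. By \eqref{eq:area}, $(1-\psi)\VV_\eps$ has mass $o(1)$.

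Fix $\delta$ and split $\xi\in C_c^1$ as $(\xi-\bar\xi)+\bar\xi$. Since $|\xi-\bar\xi|\le C\ell\|\nabla\xi\|_\infty$, the first part contributes $o(1)\|\nabla\xi\|_\infty$ to $\delta\VV_\eps(\xi)$. By Lemmas \ref{lem:compare} and \ref{lem:fv}, the second contributes at most $C\|\xi\|_\infty+(C\delta+o(1))\|\nabla\xi\|_\infty$. As $\delta$ is arbitrary, the Hahn--Banach theorem provides measures $b_\eps$ of bounded mass and $Y_\eps$ of vanishing mass with
\begin{equation}\label{eq:HB}
 \delta\VV_\eps(\xi)=\int\xi\cdot\dd b_\eps+\int\nabla\xi:\dd Y_\eps .
\end{equation}

\emph{Step 4: quantization.} We adapt Allard's constancy argument \cite{All86}, see also \cite{DR}. Along a subsequence, $|b_\eps|$ converges to a measure $b$. At $\mu$-almost every point $x_0$, $\mu$ has a tangent plane, say $\{x_d=0\}$, with multiplicity $\theta_0\in(0,\infty)$, and $b(B_r(x_0))=O(r^{d-1})$. Rescale around $x_0$ and pass to a diagonal sequence. We obtain varifolds with multiplicities $\sigma_{ij}$ that converge to $\theta_0$ times the plane. They satisfy \eqref{eq:HB} with $b_\eps$ locally bounded and $Y_\eps\to0$ in mass.

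Let $\zeta\in C^\infty_c(\R^d)$ be non-negative and equal to one on $[-1,1]^d$. For $x'\in\R^{d-1}$, let $n_\eps(x')$ be the sum of $\zeta\sigma$ over the points of the rescaled surface above $x'$. By the area formula, $n_\eps\dd x'$ is the projection of $\zeta|\nu_d|$ times the weight measure. So it converges weakly to $\theta_0\zeta(x',0)\dd x'$. Test \eqref{eq:HB} with $\zeta(x)(\xi'(x'),0)$. The integral of $\zeta(1-|\nu_d|)$ tends to zero by varifold convergence, so we get
\[
 \nabla n_\eps=b'_\eps+\dv Y'_\eps,
\]
with $b'_\eps$ of bounded and $Y'_\eps$ of vanishing mass. After a mollification that changes $n_\eps$ by $o(1)$ in $L^1$, all terms are smooth, and
\[
 n_\eps=(1-\Delta)^{-1}(n_\eps-\dv b'_\eps)-(1-\Delta)^{-1}\dv\dv Y'_\eps .
\]
The first term is precompact in $L^1_\loc$. The second tends to zero in distributions, and also in measure, by the weak $(1,1)$ bound for Calder\'on--Zygmund operators. Thus $n_\eps\to\theta_0$ in measure on $[-1,1]^{d-1}$. There, the unmollified $n_\eps$ takes values in $\Theta_\sigma$, except on the projection of the part of the surface in $\{|x_d|>1,\ \zeta>0\}$. That part has vanishing area. Since $\Theta_\sigma$ is closed, $\theta_0\in\Theta_\sigma$.
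\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
For a set $A$ of finite measure and perimeter, the functions $c_0\eps^{-1}\EE|\indy_A(\cdot+\eps Z)-\indy_A|$ converge weakly-$*$ to $|\nabla\indy_A|$, together with their total mass \cite{Dav}. Each $\rho^\alpha(x,y)$ is a linear combination of terms $|\indy_A(x)-\indy_A(y)|$, where $A$ or its complement is a union of one or two phases. Hence $\mu^h_0\to\mu[\chi^0]$, and $E_h(\chi^0)\le E_0$ for some $E_0$. The energy decreases, so the preceding results apply to every step. We denote the piecewise constant interpolations by $\Lambda^h(t)$, $\omega^h_t$, $J^h_t$, $\VV^h_t$. Then
\begin{equation}\label{eq:Lambda}
 \int_{t_1}^{t_2}\Lambda^h\dd t\le t_2-t_1+E_0 .
\end{equation}

\emph{Compactness.} By \eqref{eq:area} and Lemma \ref{lem:invade}, a subsequence satisfies $\omega^h_t\dd t\to\omega_t\dd t$ and $J^h_t\dd t\to J$ weakly-$*$. If $t_2-t_1\le1$, the choice $\lambda=(t_2-t_1)^{-1/2}$ shows that the mass of $J^h_t\dd t$ over $[t_1,t_2]$ is at most $C(t_2-t_1)^{1/2}$ for small $h$. In particular, $J$ charges no time slice. By \eqref{eq:s1},
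\[
 \limsup_{h\to0}\Big|\int\varphi\big(\chi^h(t_2)-\chi^h(t_1)\big)\dd x\Big|\le C\|\varphi\|_\infty(t_2-t_1)^{1/2}.
\]
By \eqref{eq:Fbound}, $\|P_1\chi^h-\chi^h\|_{L^1}\le C\eps$ and $\|\nabla P_1\chi^h\|_{L^1}\le C$ at each time. So $\chi^h(t)$ is precompact in $L^1_\loc$. A diagonal argument gives $\chi^h(t)\to\chi(t)$ for all $t$, with $\chi$ continuous and $\chi(0)=\chi^0$. By \eqref{eq:s4} with $b=0$ and \eqref{eq:Lambda}, the functions $t\mapsto\int\varphi\dd\mu^h_t$ have uniformly bounded variation on bounded intervals. Helly's theorem, for a countable dense set of $\varphi$, gives $\mu^h_t\to\mu_t$ for all $t$.

\emph{The velocity.} Integrate \eqref{eq:s3} in time, with $\varphi=1$ on the support of $b$. For all odd $b\in C_c([0,\infty)\times\R^d\times\X)$, we obtain
\[
 \int\kappa b\dd J\le E_0+\frac12\iint\kappa b^2\dd\omega_t\dd t .
\]
By scaling of $b$ and the Riesz theorem, there is an odd $V\in L^2(\omega_t\dd t)$ with $\int b\dd J=\iint bV\dd\omega_t\dd t$ for all such $b$.

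\emph{The equations.} All functions integrated against $J$ in Proposition \ref{prop:step} are odd, and all errors vanish after integration in time, by \eqref{eq:Lambda}. So Lemma \ref{lem:compare}, \eqref{eq:s1} and \eqref{eq:s2} yield $\mu_t=[\sigma\omega_t]$ for a.e.\ $t$, as well as (b) and (c). Here we use that $\tilde T$ in one step is $T$ in the next. Summing \eqref{eq:s4} with time-dependent $\varphi$ and $b$, we find in the limit
\[
 \int\varphi\dd\mu_t\Big|_{t=t_1}^{t=t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\sigma\partial_t\varphi+\sigma V\nu\cdot\nabla\varphi+\kappa(b^2-2bV)\varphi\big)\dd\omega_t\dd t .
\]
Letting $b\to V$ in $L^2$ gives (d).

\emph{Property {\rm(a)}.} By \eqref{eq:Lambda} and Fatou's lemma, $\liminf_h\Lambda^h(t)<\infty$ for a.e.\ $t$. For these $t$, Proposition \ref{prop:rect} shows that $\mu_t$ is rectifiable with density in $\Theta_\sigma$. It also shows that $\VV^h_t$ converges to the varifold $\VV_t$ of $\mu_t$ along \emph{every} subsequence on which $\Lambda^h(t)$ is bounded. Such a subsequence can be chosen measurably in $t$, so $\VV_t$ is measurable. The set $\{\Lambda^h>M+1\}$ has measure at most $E_0/M$. By dominated convergence on its complement, $\VV^h_t\dd t\to\VV_t\dd t$. Thus $\sigma\omega_t$ induces the varifold $\VV_t$ for a.e.\ $t$, and $\nu$ is normal to the tangent plane. \qed

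\subsection{Proof of Proposition \ref{prop:geom}}
The claim on $H$ restates (a) and (c). By (b), $\nabla(\sigma\chi)_i=-[(\sigma\iota)_i\,\nu\,\omega_t]$, where $\sigma$ acts as a matrix. On the label $(k,k')$, we have $|(\sigma\iota)_i|=|\sigma_{ik}-\sigma_{ik'}|\le\sigma_{kk'}$, with equality only if $i\in\{k,k'\}$. Since $|\nabla(\sigma\chi)_i|=\sigma_{ij}\HH$ on $\Sigma_{ij}$, it follows that $\mu_t\ge\mu[\chi(t)]$. Where the density on $\Sigma_{ij}$ equals $\sigma_{ij}$, all labels contain $i$, and by symmetry also $j$. This proves (ii).

For the transport equation, we argue as in the theory of $L^2$-flows \cite{MR,ST}. By \eqref{eq:brakke}, $\partial_t\mu+\dv(v\mu)$ is a non-positive distribution on $(0,\infty)\times\R^d$, hence a Radon measure. Let $f\in C^1(\R^{1+d})$, and let $\psi\in C^1_c(\R)$ with $\psi'(0)=1$. Test this measure with $a\psi(f/a)\varphi$ and let $a\downarrow0$. This gives $\partial_tf+v\cdot\nabla f=0$ almost everywhere on $\{f=0\}$, with respect to $\mu_t\dd t$. By (b), $\chi_i$ has locally bounded variation in space-time, and $|\nabla_{t,x}\chi_i|\ll\mu_t\dd t$. By De Giorgi's structure theorem, $\nabla_{t,x}\chi_i$ is carried by countably many $C^1$ hypersurfaces and is normal to them. Hence $(1,v)\cdot\nabla_{t,x}\chi_i=0$, which completes (i).

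If $\kappa=\sigma$, then $v=H$ by definition, and $|H|^2\mu_t\le[\sigma V^2\omega_t]$ by Jensen's inequality. So (iii) follows from (a) and (d). \qed

\section{Uniqueness of calibrated flows}\label{sec:unique}
We now prove Theorem \ref{thm:unique}. The computation is that of \cite{FHLS,HL}; we include it to show how the mobilities enter. Regard $\xi=\xi_{ij}$ as a function on $\X$, and define
\[
 \mathcal E(t)=\mu_t(\R^d)-\sum_i\int\chi_i(t)\dv\xi_i(t)\dd x .
\]
Then $\mathcal E(0)=0$. By (a) and (b), $\mathcal E(t)=\int\sigma(1-\nu\cdot\xi)\dd\omega_t$ for a.e.\ $t$, and \eqref{eq:calib} implies $|\nu-\xi|^2+d_{ij}^2\le C(1-\nu\cdot\xi)$. Letting $\varphi\to1$ in \eqref{eq:brakke}, and using (b) with mollifications of the $\xi_i$, we obtain
\[
 \mathcal E(t)\le-\int_0^t\!\!\int\big(\kappa V^2+\sigma V\dv\xi+\sigma\nu\cdot\partial_t\xi\big)\dd\omega_s\dd s .
\]
The continuous fields $(\dv B)\xi_i+(B\cdot\nabla)\xi_i-(\dv\xi_i)B-(\xi_i\cdot\nabla)B$ are divergence free. By (b),
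\[
 \int\sigma\nu\cdot\big((\dv B)\xi+(B\cdot\nabla)\xi-(\dv\xi)B-(\xi\cdot\nabla)B\big)\dd\omega_s=0 .
\]
We subtract this identity and add (c), tested with $B$. The result is $\mathcal E(t)\le\int_0^t\int(Q_1+\sigma Q_2)\dd\omega_s\dd s$, where
\begin{align*}
 Q_1&=-\kappa(V-\nu\cdot B)^2-(V-\nu\cdot B)(\kappa\,\nu\cdot B+\sigma\dv\xi),\\
 Q_2&=(1-\nu\cdot\xi)\dv B-(\nu-\xi)\cdot\nabla B\,(\nu-\xi)-(\nu-\xi)\cdot\big(D_t\xi+(\nabla B)^{\mathsf T}\xi\big)-\xi\cdot D_t\xi .
\end{align*}
By \eqref{eq:calib} and Young's inequality,
\[
 \mathcal E(t)+\frac12\int_0^t\!\!\int\kappa(V-\nu\cdot B)^2\dd\omega_s\dd s\le C\int_0^t\mathcal E(s)\dd s .
\]
Gronwall's lemma gives $\mathcal E=0$ a.e.\ and $V=\nu\cdot B$. Now (b) reads $\partial_t\chi+B\cdot\nabla\chi=0$. Bounded solutions of a transport equation with Lipschitz velocity are determined by their initial value, so $\chi=\hat\chi$. Together with Theorem \ref{thm:main}, this gives convergence of the whole family. \qed

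\appendix
\section{A lemma on stretching small sets}
The following lemma is a Lipschitz variant of the test field in \cite{Ser}; we claim no priority for it. The upper bound on the gradient is what allows us to absorb the error in \eqref{eq:stress}.

\begin{lem}\label{lem:field}
For every compact set $A\subset\R^d$ there is a Lipschitz field $\xi$ on $\R^d$ with $|\xi|\le C_d|A|^{1/d}$, such that $\nabla\xi$ is symmetric with $0\le\nabla\xi\le\Id$ a.e., and $\dv\xi\ge\frac12$ a.e.\ on $A$.
\end{lem}
\begin{proof}
We may assume $|A|>0$. Define $a$ by $|B_a|=2|A|$. Choose a positive, bounded, continuous function $f$ with $f\ge1$ on $A$ and $\int f\le|B_a|$. Let $K$ be a closed ball containing $A+B_{2a}$. Let $\mathcal C$ be the set of convex $a$-Lipschitz functions on $K$ that vanish at its centre. It is convex and compact in $C(K)$.

For $\psi\in\mathcal C$, put $f_\psi(z)=f(z+\nabla\psi(z))$. The map $z\mapsto z+\nabla\psi(z)$ does not decrease distances, so $\int_Kf_\psi\le\int f\le|B_a|$. By Brenier's theorem \cite[Theorem 2.12]{Vil}, there is exactly one $\mathcal F\psi\in\mathcal C$ whose gradient pushes the normalized measure $f_\psi\dd z$ on $K$ to the normalized Lebesgue measure on $B_a$. Uniform convergence in $\mathcal C$ implies a.e.\ convergence of the gradients. By uniqueness, $\mathcal F$ is therefore continuous, and Schauder's theorem gives a fixed point $\psi$. Its Alexandrov Hessian satisfies the Monge--Amp\`ere equation almost everywhere \cite[Theorem 4.8]{Vil}. Hence, outside a null set $K_0\subset K$, $\psi$ is twice differentiable and
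\[
 \det\nabla^2\psi(z)=\frac{|B_a|}{\int_Kf_\psi}\,f_\psi(z)\ge f(z+\nabla\psi(z)).
\]
Extend $\psi$ to a convex $a$-Lipschitz function on $\R^d$. Let $\Pi=(\mathrm{id}+\partial\psi)^{-1}$ and $\xi=\mathrm{id}-\Pi$. This is the gradient of the Moreau envelope of $\psi$. So $|\xi|\le a$, and $\nabla\xi$ is symmetric with $0\le\nabla\xi\le\Id$. In particular, $\Pi(A)$ lies in the interior of $K$.

By the area formula, $\det\nabla\Pi=0$ a.e.\ on $\Pi^{-1}(K_0)$. There, $\nabla\xi$ has the eigenvalue $1$. For almost every other $x\in A$, the point $z=\Pi(x)$ satisfies $x=z+\nabla\psi(z)$ and $\nabla\Pi(x)=(\Id+\nabla^2\psi(z))^{-1}$. Since $\det\nabla^2\psi(z)\ge f(x)\ge1$, the Hessian has an eigenvalue at least $1$. Hence $\nabla\xi(x)$ has an eigenvalue at least $\frac12$.
\end{proof}

\end{document}
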